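\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\eps}{\varepsilon}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\fs}{\mathfrak s}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\step}[1]{\medskip\noindent{\sc Step #1.}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\title{Long jumps under attack: critical exponents of long-range\\ directed percolation below the upper critical d	imension}
\author{Claude}
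\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study directed percolation on $\Z^d\times\Z$, $d\le3$, with spread-out jumps of tail index $\alpha=(d+\eps)/2$. For small $\eps>0$ this lies just below the upper critical dimension $2\alpha$. We determine to first order in $\eps$ the exponents of the critical survival probability, mean population and total progeny, and of the susceptibility. They differ from the mean-field values and agree with field-theoretic predictions from 1999. The competition for sites is made one-sided by a pecking order in which an individual is ranked by the range of the jumps of its ancestors. The population below a given rank then obeys exact differential equations in the rank. Correlation inequalities control these equations on all scales and show that the effective strength of the competition settles at order $\eps$.
\end{abstract}

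{\footnotesize\noindent\emph{AMS subject classification.} 60K35 (Primary), 60J80, 82B27, 82B28 (Secondary).\\
\emph{Keywords and phrases.} Directed percolation, L\'evy flights, pecking order, critical exponents, epsilon expansion.}

\section{Introduction}
\emph{Long-range directed percolation} is defined from the probability kernel
\[
J(\bx)=c_L\,(L\vee|\bx|)^{-d-\alpha},\qquad \bx\in\Z^d,
\]
where $0<\alpha<2$ and $L\ge1$. Sites are pairs $x=(\bx,t_x)\in\Z^d\times\Z$. Whenever $t_y=t_x+1$, an independent Poisson number of arrows with mean $\lambda J(\by-\bx)$ is drawn from $x$ to $y$. We write $x\to y$ if a path of arrows, possibly empty, leads from $x$ to $y$, and put $\cC=\{x:0\to x\}$. Thus each individual has a Poisson($\lambda$) number of children dispersed according to $J$, and among the children that land on the same site only one survives. Let $\lambda_c$ be the infimum of the $\lambda$ with $\P_\lambda(|\cC|=\infty)>0$, and set
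\[
\theta(t)=\P_{\lambda_c}(\cC\text{ meets time }t),\qquad H(t)=\E_{\lambda_c}|\{x\in\cC:t_x\le t\}| .
\]

Without competition this is a Galton--Watson process. Then $\theta(t)\asymp t^{-1}$, $H(t)\asymp t$, the critical total progeny has tail $n^{-1/2}$, and $\E_\lambda|\cC|\asymp(\lambda_c-\lambda)^{-1}$. For $d>2\alpha$ and large $L$, Chen and Sakai \cite{CS} established mean-field behaviour in the presence of competition by the lace expansion. For $d<2\alpha$, Janssen, Oerding, van Wijland and Hilhorst \cite{JOWH} and Hinrichsen and Howard \cite{HH} predicted different exponents, which they computed non-rigorously to first order in
\[
\eps=2\alpha-d .
\]
To our knowledge these predictions have not been proved.

Our approach resembles an idea of Le, Pardoux and Wakolbinger \cite{LPW}. They order the individuals of a logistic population and let every fight be won by the one that comes first. This does not change the total population, but every initial segment of it becomes autonomous, so that the order can serve as a new time parameter. We use an order adapted to scaling. Each arrow receives a \emph{rank}, typically comparable to its length. The rank of an individual is the largest rank along its ancestral line, and a contested site goes to the lowest rank. When the admissible rank is raised, the existing population is unaffected. New families are grafted onto it and are attacked by it. We compute the losses in these attacks to leading order, uniformly over all scales.

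Given $\delta>0$, write $f(t)\approx t^\beta$ if $C^{-1}t^{\beta-\delta\eps}\le f(t)\le Ct^{\beta+\delta\eps}$ for all large $t$, with a constant $C$ that may depend on $d,\eps,L,\delta$.

\begin{theorem}\label{main}
Let $d\in\{1,2,3\}$. There is $L_0$, and for each $\delta>0$ there is $\eps_0>0$, such that the following holds if $L\ge L_0$ and $0<\eps\le\eps_0$. With $\zeta=\eps/(7\alpha)$,
\[
\theta(t)\approx t^{-1+3\zeta},\qquad H(t)\approx t^{1+\zeta},\qquad \P_{\lambda_c}(|\cC|\ge n)\approx n^{-1/2+\zeta},
\]
and, as $\lambda\uparrow\lambda_c$,
\[
\E_\lambda|\cC|\approx\Big(\frac1{\lambda_c-\lambda}\Big)^{1+2\zeta}.
\]
\end{theorem}

These are the values predicted in \cite{JOWH,HH}, directly or through the usual scaling relations. The theorem locates the upper and lower exponents within $o(\eps)$ of them. It does not assert that upper and lower exponents coincide at fixed $\eps$.

Section \ref{order} introduces the ranks and the differential equations. Section \ref{apriori} bounds all losses in terms of one coupling constant $g$. Section \ref{loops} identifies them as $g\to0$. Theorem \ref{flow} in Section \ref{coupling} shows that $g$ settles at order $\eps$, and Section \ref{finish} deduces Theorem \ref{main}. The results that we use from the literature are stated in the Appendix.

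The closest rigorous results concern undirected models. Slade \cite{Sl} obtained first-order exponents for long-range $O(n)$ models and weakly self-avoiding walk below the upper critical dimension. Hutchcroft \cite{Hu} analysed undirected long-range percolation above, at and below its critical dimension. From him we take the method of differentiating with respect to a cutoff in the kernel; in the directed case this gives a version of Polchinski's equation \cite{Po}. His low-dimensional volume exponent is determined by hyperscaling. Here time has an anomalous exponent of its own, and hyperscaling is not sufficient. Our tree bounds descend from those of Aizenman and Newman \cite{AN}.

\section{A pecking order by the range of the jumps}\label{order}
Throughout, $0<\eps\le1/2$, so that $1/2<\alpha\le7/4$. Until Section \ref{coupling}, constants depend only on $d$ and on their subscripts.

Give the arrows independent ranks in $[L,\infty)$ in such a way that those of rank greater than $r$ have intensity
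\[
J_{>r}(\bx)=\lambda c_L(r\vee|\bx|)^{-d-\alpha},\qquad r\ge L.
\]
The individuals of rank at most $r$ occupy exactly the cluster formed by the arrows of rank at most $r$. We call this the model \emph{at scale $r$}. Its arrows have length at most $r$, and at scale $L$ there are none. Quantities at scale $r$ carry a subscript $r$, which we often omit. A dot denotes $r\,\partial/\partial r$.

Put $B=-\dot J_{>r}$, $j=\sum J_{>r}$ and $b=\sum B$. Then $B$ is constant on $\{|\bx|\le r\}$, vanishes elsewhere, and
\begin{equation}\label{jb}
j=\lambda(L/r)^\alpha(1+O(1/L)),\qquad b=\alpha j\,(1+O(1/L)),\qquad B(0)\asymp b\,r^{-d}.
\end{equation}
Such kernels are viewed as functions on $\Z^d\times\Z$ concentrated at time $1$. For a translation invariant function $F\ge0$ of several sites, $|F|$ is its sum over all arguments but one. If $x,y$ are among the arguments, we write
\[
\la F\ra=|B(y-x)F|,
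\]
and extend this linearly. Only the \emph{slice} $\{t_y=t_x+1\}$ contributes to $\la F\ra$.

Let $G(x)=\P_r(0\to x)$ and define
\[
\chi=\sum_xG(x),\qquad \tau=\frac1\chi\sum_x(t_x+1)G(x),\qquad \sigma=1+\lambda\,\partial_\lambda\log\chi,\qquad V=\E_r|\cC|^2 .
\]
All four equal $1$ at scale $L$. On the slice, put
\begin{align*}
N&=\P_r(a\to x,\ y\to c,\ a\to c),\qquad N^\bullet=N+\lambda\,\partial_\lambda N,\\
F_1&=\P_r(a\to x,\ y\to c,\ y\to c',\text{ and }a\to c\text{ or }a\to c'),\\
F_2&=\P_r(a\to x,\ a\to c,\ a\to c',\ y\to c),\\
F_3&=\Cov_r(\mathbf 1\{a\to x,\ a\to c'\},\mathbf 1\{y\to c\}),\qquad F=F_1+2F_2-2F_3 .
\end{align*}

\begin{proposition}\label{odes}
As long as $\chi<\infty$,
\begin{align*}
\dot\chi&=b\chi^2-\la N\ra,& (\chi\tau)^{\textstyle\cdot}&=2b\chi^2\tau-\la(t_c-t_a+1)N\ra,\\
\dot V&=3b\chi V-\la F\ra,& (\chi\sigma)^{\textstyle\cdot}&=2b\chi^2\sigma-\la N+N^\bullet\ra .
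\end{align*}
\end{proposition}
\begin{proof}
A new arrow $(x,y)$ creates the connection $a\to c$ when $a\to x$, $y\to c$ and $a\not\to c$. The first two events concern disjoint time intervals. By Russo's formula \eqref{russo},
\begin{equation}\label{dotG}
\dot G(c-a)=G*B*G(c-a)-\sum_{x,y}B(y-x)N .
\end{equation}
Summing with the weights $1$ and $t_c-t_a+1=(t_x-t_a+1)+(t_c-t_y+1)$ gives the first line. Applying $1+\lambda\partial_\lambda$ to the equation for $\chi$ gives that for $\chi\sigma$, since $B$ is proportional to $\lambda$.

The arrow creates both $a\to c$ and $a\to c'$ with probability $G(x-a)\P_r(y\to c,y\to c')-F_1$. It creates $a\to c$ in the presence of $a\to c'$ with probability $\P_r(a\to x,a\to c')G(c-y)+F_3-F_2$. Adding the symmetric case gives $\dot V$.
\end{proof}

The leading terms cancel in the ratios $Z=\tau/\chi$, $u=V/\chi^3$ and $Y=\sigma/\chi$:
\begin{equation}\label{ratios}
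\begin{gathered}
\kappa:=-\frac{\dot Z}Z=\frac{\la(t_c-t_a+1)N\ra}{\chi\tau}-\frac{2\la N\ra}\chi,\\
-\frac{\dot u}u=\frac{\la F\ra}V-\frac{3\la N\ra}\chi,\qquad
-\frac{\dot Y}Y=\frac{\la N+N^\bullet\ra}{\chi\sigma}-\frac{2\la N\ra}\chi .
\end{gathered}
\end{equation}
The \emph{coupling constant} is
\begin{equation}\label{defg}
g=u^2Z^{-1}L^{-2\alpha}r^\eps,\qquad\text{so that}\qquad g_L=L^{-d},\quad \dot g/g=\eps+2\dot u/u+\kappa .
\end{equation}

To estimate the losses we need connection functions with more arguments.

\begin{definition}
Consider finitely many labelled \emph{legs}, each placed at a site and declared a \emph{source} or a \emph{target}. Their \emph{pattern} is the bipartite graph of the pairs with source $\to$ target. For a connected bipartite graph $\cR$, let $P_\cR$ be the probability that the pattern equals $\cR$.

A \emph{shape} $\fs$ is a directed tree whose leaves are the legs. A source has an outgoing edge and a target an incoming edge. Every inner vertex has degree three, with at least one incoming and one outgoing edge. The shape is \emph{realized} if the inner vertices can be placed so that the edges are represented by paths, possibly empty, no two of which share an arrow. Let $T_\fs$ be the probability of this, and let $T^{(n)}$ be the sum of $T_\fs$ over all shapes on $n$ given legs. Finally, let
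\[
T_\fs^\bullet=\E_r[1+\Pi;\ \fs\text{ is realized}],
\]
where $\Pi$ counts the arrows whose removal destroys at least one of the connections source $\to$ target that hold in the tree $\fs$.
\end{definition}

With two legs, $T_\fs=G$ and $T_\fs^\bullet=G^\bullet:=G+\lambda\partial_\lambda G$. With three legs, $|T_\fs|=V$, by time reversal if there are two sources. Let $\fs_0$ be the shape with inner vertices $p,q$ and edges
\begin{equation}\label{Nshape}
ap,\quad px,\quad pq,\quad yq,\quad qc .
\end{equation}
On the slice, $N=T_{\fs_0}$ and $N^\bullet=T^\bullet_{\fs_0}$. To see this, take a path from $a$ to $c$ and attach $x$ and $y$ to it as in the next proof.

\begin{lemma}\label{span}
{\rm(a)} If the pattern is connected, then some shape is realized.

{\rm(b)} Split $n$ legs into two sets, and let $\cR',\cR''$ be connected patterns on them. The indicators of the events that the two patterns equal $\cR'$ and $\cR''$ have covariance at most $C_nT^{(n)}$ in absolute value.
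\end{lemma}
\begin{proof}
(a) Order the legs so that each one after the first is adjacent in the pattern to an earlier one. Join the first two by a path. For a later source, follow a path to an earlier target and stop it when it first meets the tree built so far. For a later target, do the same backwards in time. Each step subdivides an edge and produces a realized shape.

(b) By inclusion--exclusion we may replace ``equal'' by ``contain''. The covariance is then nonnegative by Harris' inequality. By the BK inequality it is at most the probability that both events occur but not disjointly. In that case a path of the first set shares an arrow with a path of the second. The joint pattern is therefore connected, and (a) applies.
\end{proof}

If $x$ is a target of $F'$ and $y$ is a source of $F''$, write $F'BF''=\sum_{x,y}F'\,B(y-x)\,F''$. Two patterns are \emph{glued} at $x,y$ by deleting these legs and joining every neighbour of $x$ to every neighbour of $y$.

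\begin{proposition}\label{hier}
For a shape $\fs$ and a connected pattern $\cR$ on $n$ legs,
\begin{align}
\dot T_\fs&\le\sum T_{\fs'}BT_{\fs''},\qquad \dot T^\bullet_\fs\le\sum\big(T^\bullet_{\fs'}BT_{\fs''}+T_{\fs'}BT^\bullet_{\fs''}\big),\label{treeineq}\\
\dot P_\cR&=\sum P_{\cR'}BP_{\cR''}+O_n\Big(\sum_{x,y}B(y-x)T^{(n+2)}\Big).\label{patflow}
\end{align}
In \eqref{treeineq}, $\fs',\fs''$ are the two halves obtained by cutting an edge of $\fs$, and the sums run over all edges. In \eqref{patflow}, the sum runs over the pairs of connected patterns that glue to $\cR$.
\end{proposition}
\begin{proof}
If $\fs$ is already realized, a new arrow cannot increase $\Pi$. If it is realized only with the new arrow, then that arrow lies on some edge, and the two halves were realized disjointly before. The BK inequality gives the first bound.

In the same situation $1+\Pi\le(1+\Pi')+(1+\Pi'')$, because an old arrow that is needed for no connection of either half is needed for no connection of $\fs$. The event $\{\fs'\text{ realized},\ \Pi'\ge k\}$ is certified by a realization of $\fs'$ together with the absence of all absent arrows. This certificate is disjoint from the realization of $\fs''$. Reimer's inequality, summed over $k\ge0$, gives the second bound.

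For \eqref{patflow}, add the tail $x$ of the new arrow as a target and its head $y$ as a source. Configurations in which the $n+2$ legs have a connected pattern contribute to the error, by Lemma \ref{span}(a). In any other configuration, the arrow changes the indicator of the pattern $\cR$ exactly when there are two components, one containing $x$ and the other $y$, which glue to $\cR$. The change is then $+1$. We drop the requirement that there be no connections between the two sets of legs, and factorize the probability. Both operations contribute to the error, by Lemma \ref{span}.
\end{proof}

All these sums are well behaved when $\chi<\infty$. Indeed $\sum_\bx G(\bx,t)$ is submultiplicative in $t$, so it decays exponentially, uniformly in a neighbourhood of $(r,\lambda)$. The range is finite, the BK inequality bounds $T_\fs$ by a tree of factors $G$, and $\Pi$ is at most a multiple of the time spanned by the legs. Hence all sums with polynomial weights converge locally uniformly, are continuous in $(r,\lambda)$, and are locally Lipschitz in $r$.

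\section{A priori bounds}\label{apriori}
Fix a small $\eta>0$ and assume $L\ge1/\eta$. The constants in this section do not depend on $\eta$ once it is small enough. A scale $R$ is \emph{good} if
\[
|j\chi-1|\le\eta\quad\text{and}\quad g\le\eta^2\qquad\text{on }[L,R].
\]
By \eqref{jb} and \eqref{defg}, at good scales
\begin{equation}\label{ghat}
\chi\asymp(r/L)^\alpha,\qquad \hat g:=B(0)\,\frac{V^2}{\chi^2\tau}\asymp g .
\end{equation}
We measure the losses by
\[
e=\frac{\la N\ra}\chi+\frac{\la(t_c-t_a+1)N\ra}{\chi\tau}+\frac{\la N^\bullet\ra}{\chi\sigma}+\frac{\la F_1+F_2+F_3\ra}V .
\]

\begin{proposition}\label{closing}
At every good scale, and slightly beyond it, $e\le Cg$. Lemmas \ref{moments}--\ref{trees} below hold at all good scales.
\end{proposition}

We first prove the lemmas under the additional assumption that $e\le\eta$ up to the good scale considered. By Proposition \ref{odes}, this gives
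\begin{equation}\label{rates}
b\chi,\quad \dot\chi/\chi,\quad\dot\tau/\tau,\quad\dot\sigma/\sigma,\quad\dot V/(3V)\ =\ \alpha+O(\eta).
\end{equation}
Distances are measured with $w(x)=|\bx|/r+|t_x|/\tau$, which satisfies $\dot w\le-w/3$.

\begin{lemma}\label{moments}
We have $\sum(t_x+1)^lG\le C_l\chi\tau^l$ for all $l\ge0$, $\sum w^2G\le C\chi$, and $\sum w^2G^\bullet\le C\chi\sigma$.
\end{lemma}
\begin{proof}
Put $M_l=\sum(t_x+1)^lG$. By \eqref{dotG}, $\dot M_l\le b\sum_i\binom liM_iM_{l-i}$. The coefficient of $M_l$ is $2b\chi$, while $\chi\tau^l$ grows at rate $(l+1)(\alpha+O(\eta))$. Since $M_0=\chi$ and $M_1=\chi\tau$, the first claim follows by induction.

By spatial symmetry, $X=\sum|\bx|^2G$ satisfies $\dot X\le2b\chi X+b\chi^2r^2$. As $2\alpha\le\alpha+2-1/4$, we get $X\le C\chi r^2$.

Finally, $X_l=\sum w^lG^\bullet/(\chi\sigma)$ satisfies $X_0=1$ and, by \eqref{treeineq}, $\dot X_l\le(-l/3+O(\eta))X_l+C\sum_{i<l}X_i$ for $l=1,2$.
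\end{proof}

For $r\le R$ let $K=J_{>r}-J_{>R}$, and define the two-point function without further attacks by
\[
S=\sum_{i\ge0}G_r*(K*G_r)^{*i}.
\]
Splitting a path at its arrows of rank greater than $r$ shows that $G_R\le S$. Write $\hat G(k,\omega)=\sum_xG(x)\exp(ik\cdot\bx+i\omega(t_x+1))$, define $\hat S$ likewise, and let $\hat K(k)$ be the spatial Fourier transform of $K$. Put $\phi=\hat G/\chi$.

\begin{lemma}\label{window}
Let $r=L\vee(R/M)$, and suppose $\bar e=\sup_{[r,R]}e$ is small enough in terms of $M$. Then $Z,u,Y$ vary by factors $1+O_M(\bar e)$ on $[r,R]$, and $|S|=\chi_R(1+O_M(\bar e))$. If $|k|R+|\omega|\tau_R\le D$ and $M\ge M(D)$, then
\begin{equation}\label{riccati}
\chi_R/\hat S=1+\chi_R(|K|-\hat K(k))+\tau_R(e^{-i\omega}-1)+O_D(M^{-1/4})+O_{D,M}(\bar e).
\end{equation}
\end{lemma}
\begin{proof}
The first claim follows from \eqref{ratios}. Integrating the equation for $1/\chi$ gives $1/\chi_r-|K|=(1+O_M(\bar e))/\chi_R$, and the left side is $1/|S|$. By Lemma \ref{moments}, for small arguments
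\[
1/\phi_r=1+\tau_r(e^{-i\omega}-1)+O(\omega^2\tau_r^2+|k|^2r^2).
\]
For $r=L$ this holds for all arguments, without the error. Insert it in $1/\hat S=1/\hat G_r-\hat K$. After multiplication by $\chi_R$, the error is $O_D(M^{-\alpha}+M^{\alpha-2})$.
\end{proof}

For a kernel $G\ge0$, let $\|G\|_2$ be the $\ell^2$ norm of $t\mapsto\sum_\bx G(\bx,t)$.

\begin{lemma}\label{ltwo}
There is a constant $A$ such that $|\phi|\le1/4$ whenever $|k|r\le1$ and $A/\tau\le|\omega|\le\pi$. Moreover $\|G\|_2\le C\chi\tau^{-1/2}$ and $\|G^\bullet\|_2\le C\chi\sigma\tau^{-1/2}$.
\end{lemma}
\begin{proof}
Take $A>\pi$ and consider the earlier scale $R$ at which $|\omega|\tau_R=A$. In \eqref{riccati}, the second term is bounded because $|k|R\le1$, and the third has modulus at least $2A/\pi$. Choosing $A$ large, then $M$ large and then $\eta$ small gives $|\phi_R|\le1/4$. This bound persists at later scales, because \eqref{dotG} implies
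\begin{equation}\label{modphi}
|\phi|^{\textstyle\cdot}\le b\chi(|\phi|^2-|\phi|)+2e .
\end{equation}
By Plancherel's identity it follows that
\[
\|G\|_2^{\textstyle\cdot}\le b\|G*G\|_2\le\tfrac14b\chi\|G\|_2+C\chi\tau^{-1/2}.
\]
Since $\chi\tau^{-1/2}$ grows at rate $\alpha/2+O(\eta)$, this proves the bound on $\|G\|_2$. The last bound follows by integrating $\|G^\bullet\|_2^{\textstyle\cdot}\le2b\chi\sigma\|G\|_2$.
\end{proof}

Restricting a function to the slice requires some regularity in time. Let $T\ge0$ be a function of $n$ legs, and let $\bar T(t_1,\dots,t_n)$ be its sum over the spatial positions of all legs but one. For a set $I$ of legs define
\[
\|T\|_I=\inf\sum_m\ \prod_{i\in I}\|f_{m,i}\|_{\ell^2}\prod_{i\notin I}\|f_{m,i}\|_{\ell^1}.
\]
The infimum is over countable families of nonnegative sequences with $\bar T\le\sum_m\sum_{s\in\Z}\prod_if_{m,i}(t_i-s)$. This quantity is monotone and subadditive in $T$, and $\|T\|_I\le\|T\|_\emptyset=|T|$. Young's inequality and the Cauchy--Schwarz inequality give three rules.
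\begin{description}
\item{(N1)} If the glued legs are not in $I'\cup I''$, then $\|T'BT''\|_{I'\cup I''}\le b\,\|T'\|_{I'}\|T''\|_{I''}$. The same holds for any kernel in place of $B$, with its total mass in place of $b$.
\item{(N2)} Convolving a leg $i\in I$ of $T$ with a kernel $Q\ge0$ gives a function of norm at most $|Q|\,\|T\|_I$, and also at most $\|Q\|_2\|T\|_{I\setminus\{i\}}$.
\item{(N3)} If $x,y\in I$, then $\|\sum_{x,y}\mathbf 1\{t_y=t_x+1\}T\|_{I\setminus\{x,y\}}\le\|T\|_I$.
\end{description}
We normalize by
\[
A_n=\chi\,(V/\chi)^{n-2},\qquad [T]_I=\tau^{|I|/2}\|T\|_I/A_n .
\]
By (N3), closing a loop costs a factor $\hat g$:
\begin{equation}\label{loopcost}
\Big[\sum_{x,y}B(y-x)T\Big]_I\le\hat g\,[T]_{I\cup\{x,y\}} .
\end{equation}

\begin{lemma}\label{trees}
Let $\fs$ have $n$ legs, $3\le n\le7$. Let $I$ be any set of legs, and let $w$ be the diameter of the set of legs outside $I$. Then $[w^lT_\fs]_I\le C$ and $[w^lT_\fs^\bullet]_I\le C\sigma$ for $l=0,1,2$.
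\end{lemma}
\begin{proof}
Let $X=[w^lT_\fs]_I$ and $\iota=0$, or $X=[w^lT^\bullet_\fs]_I/\sigma$ and $\iota=1$. At scale $L$ we have $X\le1$. We use lexicographic induction on $(\iota,n,|I|,l)$ in \eqref{treeineq}. Under gluing, $w\le w'+w''+2$.

Cutting an inner edge gives shapes with fewer legs, and contributes at most $C$ by (N1). Cutting the edge at a leg in $I$ contributes at most $C$, by (N2), Lemma \ref{ltwo} and the bound for the smaller set $I$. Cutting the edge at a leg outside $I$ contributes $b\chi X$, plus terms in which a power of the weight or the mark $\bullet$ falls on $G$. The latter are bounded by induction and Lemma \ref{moments}. With \eqref{rates} we obtain
\[
\dot X\le\Big(\big(n-|I|+\tfrac12|I|-(2n-3)-\iota\big)\alpha-\tfrac l3+O(\eta)\Big)X+C .
\]
The coefficient is negative and bounded away from zero unless $n=3$, $I=\emptyset$ and $\iota=l=0$. In that case $X=1$.
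\end{proof}

\begin{proof}[Proof of Proposition \ref{closing}]
By Lemma \ref{span}, $0\le F_i\le CT^{(5)}$. Lemma \ref{trees} and \eqref{loopcost} therefore give $e\le Cg$. The norms in Lemma \ref{trees} are continuous in $r$. So this bound, with a doubled constant, holds slightly beyond $L$ and slightly beyond any good scale up to which $e\le\eta$. Since $C\eta^2<\eta$ for small $\eta$, the additional assumption never fails at a good scale.
\end{proof}

\section{Convergence of the losses as $g\to0$}\label{loops}
This section shows that $Z$ and $u$ decay at rates in the ratio $1:4$.

\begin{proposition}\label{oneloop}
There is $c_0>0$ with the following property. For each $\delta>0$ there is $\gamma(\delta)>0$ such that, at every good scale $R\ge L/\gamma(\delta)$ with $g\le\gamma(\delta)$,
\[
\kappa\ge c_0g,\qquad|\dot u/u+4\kappa|\le\delta g,\qquad \dot Y/Y\ge-2\kappa-\delta g .
\]
\end{proposition}
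\begin{proof}
It suffices to consider a sequence of parameters $(\eps,L,\lambda,R)$ with $R$ good, $g_R\to0$ and $R/L\to\infty$, along which $\alpha$ and $j_R\chi_R$ converge. We rescale space by $R$ and time by $\tau_R$, which tends to infinity. Put $r=R/M$ and $m=\chi_r/\chi_R\asymp M^{-\alpha}$. Limits are taken first along the sequence and then as $M\to\infty$. By Proposition \ref{closing} and \eqref{defg}, $\bar e=O_M(g_R)$ in Lemma \ref{window}.

Steps 1--3 find the limits of the connection functions on the slice. Steps 4--6 evaluate the terms of \eqref{ratios}.

\step{1} By \eqref{riccati}, for each $k$,
\begin{equation}\label{line}
\phi_R(k/R,\omega/\tau_R)\to\frac1{1+\psi(k)-i\omega},\qquad \psi(k)=c_1\int(1-\cos k\cdot\bx)\,(|\bx|^{-d-\alpha}-1)^+d\bx,
\end{equation}
locally uniformly in $\omega$, where $c_1\asymp1$. The convergence is in fact uniform in $|\omega|\le\pi\tau_R$. Indeed, if $M\ge|k|$ and $|\omega|\ge CM^\alpha$, then $|\phi_r|\le1/4$ at this argument by Lemma \ref{ltwo}, and \eqref{modphi} gives $|\phi_R|\le M^{-\alpha/2}+o(1)$. The same limit holds for $\hat S/\chi_R$.

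The limit is the transform of $S_\infty=\mathbf 1_{\{t>0\}}e^{-t}p_t(d\bx)\,dt$, where $\hat p_t=e^{-t\psi}$. Each $p_t$ is symmetric, has a density, and has variance at most $Ct$. Moreover
\begin{equation}\label{semigroup}
S_\infty*S_\infty=t\,S_\infty .
\end{equation}

\step{2} For patterns with at most five legs, let $\tilde P_\cR$ solve \eqref{patflow} without the error on $[r,R]$, starting from $P_\cR$ at scale $r$. With two legs the solution is $S$. By Lemma \ref{trees} and \eqref{loopcost}, the error in \eqref{patflow} is $O(g)$ in each norm $[\,\cdot\,]_I$. Apply Gronwall's lemma to the absolute value of $P_\cR-\tilde P_\cR$, inductively in the number of legs and using (N1) and (N2). This shows that its norms are $O_M(g_R)$. With two legs we get in particular $\|S\|_2\le C\chi_R\tau_R^{-1/2}$ along the tail of the sequence.

The solution is explicit. With $\bar S=\delta_0+K*S$, differentiation in $R$ gives
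\[
\dot{\bar S}=\bar S*B*S,\qquad (K*\bar S)^{\textstyle\cdot}=\bar S*B*\bar S .
\]
Hence, for $n\ge3$, $\tilde P_\cR$ is a sum of tree diagrams. Each inner vertex carries a connected pattern with at least three legs, weighted by its probability at scale $r$, and these patterns glue to $\cR$. Inner edges carry $K*\bar S$ and outer edges carry $\bar S$.

By Lemma \ref{window}, up to factors $1+o(1)$,
\begin{equation}\label{sizes}
|\bar S|=\frac1m,\qquad|K|=\frac{1-m}{\chi_r},\qquad \frac{\tau_r}{\tau_R}=\frac{\sigma_r}{\sigma_R}=m,\qquad\frac{V_r}{V_R}=m^3 .
\end{equation}
So a diagram with $v$ inner vertices has mass at most $Cm^{n-2-v}A_n$, with $A_n$ taken at scale $R$. Its norm $[\,\cdot\,]_{\{x,y\}}$ is at most $Cm^{n-2-v}$ as well. To check this at the legs $x,y$, use the bound on $\|S\|_2$ for the part $K*S$ of $\bar S$, and Lemma \ref{trees} at scale $r$ for the part $\delta_0$. The latter part comes with the extra factor $m(\tau_R/\tau_r)^{1/2}\le Cm^{1/2}$.

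Thus, at a cost $O(m^{1/2})$ in this norm, we may keep only the diagrams with $v=n-2$, which are shapes, and replace every $\bar S$ by $K*S$.

\step{3} Let $\cR$ have $n\in\{4,5\}$ legs, including a target $x$ and a source $y$ that are not adjacent. Consider the finite measure
\begin{equation}\label{slicemeasure}
\tau A_n^{-1}\,\mathbf 1\{t_y=t_x+1\}\,P_\cR
\end{equation}
at scale $R$, on rescaled configurations of legs modulo translation. We claim that it converges weakly to $\sum_\fs\mu_\fs$, summed over the shapes whose connections are exactly those of $\cR$. Here $\mu_\fs$ is obtained by putting $S_\infty$ on every edge and inserting the Dirac factor $\delta(t_y-t_x)$.

By (N3), the errors of Step 2 are small in total variation. For a remaining diagram, write the indicator of the slice as a Fourier integral. The characteristic function is then an integral over $|\omega|\le\pi\tau_R$ of a product of transforms of edges and vertices. The frequency $\omega$ runs along the path from $x$ to $y$ in the tree. This path has at least three edges, since a path of two edges would be directed from $y$ to $x$.

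Two of these edges are bounded in $L^2(d\omega)$ by Step 2. A third is uniformly small for large $|\omega|$ by Step 1. All other normalized factors are bounded. Hence large frequencies contribute arbitrarily little. On bounded frequencies the factors $S$ converge by \eqref{line}. The normalized transforms of $K$ and of the vertices tend to $1$ as $M\to\infty$, the latter by Lemma \ref{trees} at scale $r$ with $l=1$ and $I=\emptyset$. L\'evy's continuity theorem proves the claim.

Since $B$ is constant on a ball and $p_t$ has a density, it follows that
\begin{equation}\label{looplimit}
\frac{\la P_\cR\ra}{\hat g\,A_{n-2}}\to\sum_\fs\mu_\fs(|\by-\bx|\le1).
\end{equation}
We may also insert the weight $(t_c-t_a+1)/\tau$, which is uniformly integrable by Lemma \ref{trees} with $l=2$.

\step{4} Consider the shape \eqref{Nshape}. On the slice, the duration $t$ of $pq$ is the sum of the durations of $px$ and $yq$. The edges $ap$ and $qc$ have independent durations of mean one. Put
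\[
\nu_i=\int_0^\infty t^{i+1}e^{-2t}\,p_{2t}(|\bx|\le1)\,dt,\qquad i=0,1 .
\]
The variance bound on $p_t$ gives $\nu_1\ge c>0$. By Step 3,
\begin{equation}\label{kappalim}
\frac{\la N\ra}{\hat g\chi}\to\nu_0,\qquad\frac{\la(t_c-t_a+1)N\ra}{\hat g\chi\tau}\to2\nu_0+\nu_1,\qquad\text{hence}\qquad\frac\kappa{\hat g}\to\nu_1 .
\end{equation}

A shape with sources $a,y$ and targets $x,c,c'$ has exactly one vertex with two incoming edges. If it does not connect $y$ to $x$, it therefore arises from \eqref{Nshape} by attaching a further target to one of the five edges, up to exchanging $c$ and $c'$. By \eqref{semigroup}, attaching a target to an edge weights the shape by the duration of that edge. The resulting contributions to \eqref{looplimit} are
\begin{equation}\label{table}
\begin{array}{c|ccccc}
\text{edge}&ap&px&pq&yq&qc\\\hline
\text{contribution}&\nu_0&\nu_1/2&\nu_1&\nu_1/2&\nu_0
\end{array}
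\end{equation}
The event in $F_1$ admits attachment to $qc$, and attachment to $yq$ with either labelling of $c,c'$. The event in $F_2$ admits attachment of $c'$ to $ap$, $px$, $pq$ or $qc$. Therefore
\begin{equation}\label{F12}
\frac{\la F_1\ra}{\hat gV}\to\nu_0+\nu_1,\qquad\frac{\la F_2\ra}{\hat gV}\to2\nu_0+\frac32\nu_1 .
\end{equation}

\step{5} We show that
\begin{equation}\label{F3}
\la F_3\ra/(\hat gV)\to\nu_0 .
\end{equation}
Suppose the two events in $F_3$ occur but not disjointly. Since $t_y>t_x$, a path from $y$ to $c$ shares an arrow with a path from $a$ to $c'$. Then both sources are connected to both $c$ and $c'$. Only attachment to $qc$ gives this pattern, so the BK inequality yields the upper bound in \eqref{F3}.

For the lower bound let $\cF$ be generated by the arrows of rank at most $r$. By Harris' inequality, $F_3$ is at least the expected conditional covariance given $\cF$. Order the remaining arrows by time and then by rank. For such an arrow $f=(x',y')$, let $\E_f$ denote conditional expectation given $\cF$ and the earlier arrows. The arrow $f$ creates the first event of $F_3$ on $U\setminus U'$, and the second on $W\setminus W'$, where
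\begin{align*}
U&=\{a\to x,\ a\to x',\ y'\to c'\},&U'&=U\cap\{a\to c'\},\\
W&=\{y\to x',\ y'\to c\},&W'&=W\cap\{y\to c\}.
\end{align*}
The covariance identity \eqref{covid} and the conditional Harris inequality give
\[
F_3\ge\int K(df)\,\Big(\E\big[\E_f\mathbf 1_U\,\E_f\mathbf 1_W\big]-\P(U'\cap W)-\P(U\cap W')\Big).
\]
On each of the last two events, the seven legs have a connected pattern. We have $\sup K\le C_MB(0)$. Lemma \ref{trees} and two applications of (N3) show that these terms contribute $O_M(g^2V)$ to $\la F_3\ra$.

The first term factorizes over the times before and after $f$. It contributes exactly $\la N\ra\,|K|\,V^\circ$, where $V^\circ=\E_R[\E_R(|\cC|\mid\cF)^2]$.

To bound $V^\circ$, apply \eqref{covid} to the conditional variance of $|\cC|$. Adding $f$ increases $|\cC|$ by at most $\mathbf 1\{0\to x'\}$ times the size of the cluster of $y'$. Hence $V\le V^\circ+\chi|K|V^\circ$. By \eqref{sizes},
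\[
|K|V^\circ\ge\frac V\chi\cdot\frac{\chi|K|}{1+\chi|K|}=\frac V\chi\,(1-m+o(1)).
\]
Together with \eqref{kappalim} this proves \eqref{F3}. From \eqref{F12} and \eqref{F3} we get $\la F\ra/(\hat gV)\to3\nu_0+4\nu_1$. By \eqref{ratios}, $-\dot u/(u\hat g)\to4\nu_1$.

\step{6} By comparison, $N^\bullet$ is at most the solution of \eqref{treeineq} with equalities, started at scale $r$. The second equation is the linearization of the first. So this solution consists of the diagrams of Step 2 for the shape $\fs_0$, now with vertices $T_\fs$, in which one vertex or one factor $G_r$ is marked by $\bullet$.

We divide by $\sigma_R$. Marking a vertex gives $O(m)$, by Lemma \ref{trees} and \eqref{sizes}. Marking the factors $G_r$ on an edge convolves that edge with $K*G_r^\bullet*\bar S$. This kernel has mass $\sigma_R(1-m+o(1))$, and after normalization it converges weakly to $S_\infty$ by Lemma \ref{moments} and Step 1. The estimates of Steps 2 and 3 are unaffected by this additional convolution. Adding the five entries of \eqref{table},
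\[
\limsup\la N^\bullet\ra/(\hat g\chi\sigma)\le2\nu_0+2\nu_1 .
\]
Since $\sigma_R\to\infty$, \eqref{ratios} gives $\limsup(-\dot Y/(Y\hat g))\le2\nu_1$. In view of \eqref{ghat} and \eqref{kappalim}, the proposition is proved.
\end{proof}

\section{The flow of the coupling constant}\label{coupling}

\begin{theorem}\label{flow}
Let $L\ge L_0(d)$ and let $\eps$ be small enough.
\begin{description}
\item{\rm(a)} If $|j\chi-1|\le\eta$ on $[L,R]$, then $R$ is good.
\item{\rm(b)} There is a value $\lambda_*$ for which all scales are good.
\item{\rm(c)} There is $r_1=r_1(\eps,L)$ such that $g\asymp\eps$ at all good scales $r\ge r_1$. Given $\delta>0$, if $\eps\le\eps_0(\delta)$, then at good scales and uniformly in $\lambda$,
\[
\tau\approx r^{\alpha(1-\zeta)},\qquad V/\chi\approx r^{\alpha(2-4\zeta)},\qquad \sigma\ge c_{\eps,L}\,r^{\alpha(1-2\zeta)-\delta\eps}.
\]
\end{description}
\end{theorem}
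\begin{proof}
(a) Put $\gamma_0=\min(\gamma(c_0),\eta^2/2)$. At good scales, \eqref{defg} and Proposition \ref{closing} give
\begin{equation}\label{crude}
|\dot g/g-\eps|\le Cg .
\end{equation}
In particular $\dot g\le g$. If $L\ge\gamma_0^{-2}$, then $g\le\gamma_0$ up to scale $L/\gamma_0$. Beyond that scale, and while $g\le\gamma_0$, Proposition \ref{oneloop} gives
\begin{equation}\label{damping}
\dot g/g\le\eps-7\kappa+2c_0g\le\eps-5c_0g .
\end{equation}
For $\eps<5c_0\gamma_0$, the coupling thus stays at most $\gamma_0$. Goodness can only be lost through the condition on $j\chi$.

(b) We have $j_L\chi_L=\lambda$ and
\[
(\log j\chi)^{\textstyle\cdot}=(b/j)(j\chi-1)+O(g).
\]
Since $g\le\eta^2$, the function $j\chi$ leaves $[1-\eta,1+\eta]$ strictly when it first reaches an endpoint. Consider the values $\lambda\in[1-\eta,1+\eta]$ for which it leaves at the top, and those for which it leaves at the bottom. These two sets are relatively open and disjoint, and each contains an endpoint. They cannot cover the interval.

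(c) By \eqref{crude}, \eqref{damping} and $g_L=L^{-d}$, we have $c\eps\le g\le C\eps$ from some scale $r_1\ge L/\eps$ on, with $r_1$ independent of $\lambda$. For small $\eps$, Proposition \ref{oneloop} then applies with any prescribed $\delta'$, and
\[
\dot g/g=\eps-7\kappa+O(\delta'\eps).
\]
As $\log g$ stays in a bounded interval,
\[
\int_{r_1}^r\kappa\,\frac{d\rho}\rho=\Big(\frac\eps7+O(\delta'\eps)\Big)\log\frac r{r_1}+O(1).
\]
Taking $\delta'$ a small multiple of $\delta$, we obtain $Z\approx r^{-\eps/7}$, $u\approx r^{-4\eps/7}$ and $Y\ge c_{\eps,L}\,r^{-2\eps/7-\delta\eps}$. It remains to use $\chi\asymp(r/L)^\alpha$.
\end{proof}

\section{Removal of the cutoff and proof of Theorem \ref{main}}\label{finish}
We now admit all ranks. Write $s_r=V_r/\chi_r$.

\begin{proposition}\label{transfer}
We have $\lambda_*=\lambda_c$. For this value and all $r\ge L$,
\begin{gather*}
\P_{\lambda_c}(|\cC|\ge s_r/2)\ge c\chi_r/s_r,\qquad \P_{\lambda_c}(|\cC|\ge s_r)\le C\chi_r/s_r,\\
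H(2\tau_r)\ge\chi_r/2,\qquad H(\tau_r)\le C\chi_r,\qquad\theta(\lceil\tau_r/2\rceil-1)\ge c\chi_r/s_r .
\end{gather*}
\end{proposition}
\begin{proof}
Take $\lambda=\lambda_*$. By Lemmas \ref{span} and \ref{trees}, $\E_r|\cC|^3\le C\chi s_r^2$. Apply the Paley--Zygmund inequality to the size-biased law of $|\cC|$, and to $t_x+1$ under $G/\chi$. This gives
\begin{equation}\label{PZ}
\E_r[|\cC|;\,|\cC|\ge s_r/2]\ge c\chi,\qquad\sum_{t_x+1\ge\tau/2}G(x)\ge c\chi,
\end{equation}
with $c$ independent of $\eta$. The two lower bounds on probabilities follow by the Cauchy--Schwarz inequality, and the lower bound on $H$ by Markov's inequality.

For the upper bound on the tail we use the pecking order once more. Explore the family of the origin at scale $r$. Then take in turn the arrows of higher rank that leave explored sites, and explore the family at scale $r$ of the head of each, suppressing it at all sites already taken. Each such family is contained in an independent copy of the first. So $|\cC|$ is dominated by the total weight of a Galton--Watson tree in which a vertex has a weight $W$, distributed as $|\cC|$ at scale $r$, and a Poisson($jW$) number of children.

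Put $f(z)=\E_r[1-\exp(-z|\cC|)]$. Iterating over generations shows that $\E_{\lambda_*}[1-\exp(-h|\cC|)]\le f(z)$ whenever $h+jf(z)\le z$. For $z=1/s_r$, \eqref{PZ} gives $f(z)\le(1-c')\chi z$. Since $j\chi\le1+\eta$ and $\eta$ is small, we may take $h=c'z/2$. This proves the upper bound on the tail.

Similarly, \eqref{PZ} gives $Q:=\sum G(x)\exp(-(t_x+1)/\tau)\le(1-c')\chi$. Splitting paths at their arrows of rank greater than $r$ yields $H(\tau)\le CQ/(1-jQ)\le C\chi$.

Finally, $\chi_r/s_r\to0$ by \eqref{rates}, so $\cC$ is finite almost surely at $\lambda_*$. Its mean is at least $\sup_r\chi_r=\infty$. Proposition \ref{sharp} gives $\lambda_*=\lambda_c$.
\end{proof}

\noindent{\sc Completion of the proof of Theorem \ref{main}.}
Constants may now depend on $\eps$ and $L$. Exponents are computed up to $o(\eps)$, uniformly in $L\ge L_0$, as Theorem \ref{flow}(c) allows.

\step{1} Both $s_r$ and $\tau_r$ increase continuously from $1$ to $\infty$. Proposition \ref{transfer} and Theorem \ref{flow}(c) give the exponents
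\[
\frac{1-4\zeta}{2-4\zeta}=\frac12-\zeta+O(\eps^2),\qquad\frac1{1-\zeta}=1+\zeta+O(\eps^2),\qquad\frac{1-4\zeta}{1-\zeta}=1-3\zeta+O(\eps^2)
\]
for the tail of $|\cC|$, for $H$, and for the lower bound on $\theta$, respectively.

\step{2} For the upper bound on $\theta$ we adapt a recursion of Kozma and Nachmias \cite{KN}. A path from the origin to time $3t$ either uses only ranks at most $r$ between times $t$ and $2t$, or uses an arrow $(x,y)$ of higher rank with $t\le t_x<2t$. In the second case the family of $y$ survives for time $t$.

Count the sites $x\in\cC$ with $t\le t_x<2t$ such that $\cC$ has at most $n$ sites up to time $t_x$. Their expected number is at most $n\theta(t)$. By the Markov property,
\[
\theta(3t)\le\P_{\lambda_c}(|\cC|>n)+n\,j_r\,\theta(t)^2+H(t)\sum_\bx G_r(\bx,t).
\]
Choose $r$ with $\tau_r=t^{1-\eps^2}$. Lemma \ref{moments} with large $l$ bounds the last term by $Ct^{-2}$. Moreover $\P_{\lambda_c}(|\cC|>n)\le Cn^{-\beta_1}$ and $j_r\le Ct^{-\beta_2}$, where $\beta_1=\frac12-\zeta+o(\eps)$ and $\beta_2=1+\zeta+o(\eps)$. Optimizing over $n>0$,
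\[
\theta(3t)\le C\big(t^{-\beta_2}\theta(t)^2\big)^{\beta_1/(1+\beta_1)}+Ct^{-2}.
\]
Put $\beta=\beta_1\beta_2/(1-\beta_1)=1-3\zeta+o(\eps)$ and $X_i=3^{i\beta}\theta(3^i)$. Then $X_{i+1}\le CX_i^{2\beta_1/(1+\beta_1)}+C$. The exponent is less than one, so $(X_i)$ is bounded. Since $\theta$ decreases, $\theta(t)\le Ct^{-\beta}$.

\step{3} Let $\lambda=\lambda_c-\Delta$ with $\Delta>0$ small. Since $j\chi$ increases with $\lambda$ and $\E_\lambda|\cC|<\infty$, the function $j\chi$ leaves $[1-\eta,1+\eta]$ at the bottom, say at scale $R$. Splitting paths gives
\[
\E_\lambda|\cC|\le\frac{\chi_R}{1-j_R\chi_R}\le CR^\alpha .
\]
By monotonicity and Theorem \ref{flow}(a), $R$ is good for every parameter in $[\lambda,\lambda_c]$. On this interval $\log(j_R\chi_R)$ varies by at most $1$, and its derivative with respect to $\log\lambda$ is $\sigma_R$. Theorem \ref{flow}(c) gives $\Delta\le CR^{-\alpha(1-2\zeta)+o(\eps)}$. Hence $\E_\lambda|\cC|\le C\Delta^{-1-2\zeta+o(\eps)}$.

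\step{4} The matching lower bound is Newman's inequality \cite{Ne}, which we derive by the entropy argument of \cite{DM}. Reveal the arrows out of the sites of $\cC$, one site at a time, until $n$ sites are found or the cluster is exhausted. The law of this exploration under $\P_\lambda$ has relative entropy at most $C\Delta^2\E_\lambda|\cC|$ with respect to its law under $\P_{\lambda_c}$. Relative entropy dominates the squared Hellinger distance, so
\[
\P_{\lambda_c}(|\cC|\ge n)\le2\P_\lambda(|\cC|\ge n)+C\Delta^2\E_\lambda|\cC|\le(2/n+C\Delta^2)\,\E_\lambda|\cC| .
\]
With $n=\lceil\Delta^{-2}\rceil$, Step 1 gives $\E_\lambda|\cC|\ge c\Delta^{-1-2\zeta+o(\eps)}$. \qed

\begin{remark}
The bound $g\asymp\eps$ also gives a hyperscaling relation with no error in the exponent. By \eqref{ghat} it says that $s_r^2\asymp\chi_r\tau_rr^d$, with constants depending on $\eps$ and $L$. Put $n_t=\big(t\,H(t)^{1+d/\alpha}\big)^{1/2}$. Proposition \ref{transfer} and \eqref{rates} then show that
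\[
\P_{\lambda_c}(|\cC|\ge n_t)\asymp H(t)/n_t .
\]
\end{remark}

\section{Appendix}
\subsection{Correlation inequalities and sharpness}
Two events occur \emph{disjointly} if they can be certified by the values of disjoint sets of coordinates.

\begin{proposition}
{\rm(1) (Harris)} Square integrable increasing functions of independent variables, or of a Poisson process, are nonnegatively correlated; see \cite{LP1}.

{\rm(2) (BK, Reimer)} For finitely many independent Bernoulli variables, the probability that two events occur disjointly is at most the product of their probabilities \cite{BK,Re}.
\end{proposition}
At a finite scale, and for fixed positions of the legs, our events involve finitely many pairs of sites. Part (2) applies to them after replacing each Poisson number of arrows by a binomial number of parallel bonds and passing to the limit.

\begin{proposition}[Aizenman and Barsky \cite{AB}]\label{sharp}
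If $\lambda<\lambda_c$, then $\E_\lambda|\cC|<\infty$.
\end{proposition}

\subsection{Two formulas for Poisson processes}
Let $\xi$ be a Poisson process with intensity $K$, and write $D_f\Phi=\Phi(\xi+\delta_f)-\Phi(\xi)$. The following statements can be found in \cite{LP1,LP2}.

\begin{proposition}
{\rm(1)} If $\Phi$ is bounded and the finite intensity $K$ depends on a parameter, with derivative $\dot K$, then
\begin{equation}\label{russo}
(\E\Phi)^{\textstyle\cdot}=\int\E[D_f\Phi]\,\dot K(df).
\end{equation}
In particular, by Mecke's formula, if $K$ is proportional to $\lambda$ and $U$ is increasing, then $\lambda\partial_\lambda\P(U)$ is the expected number of points whose removal destroys $U$.

{\rm(2)} Suppose the points are ordered by a measurable real function whose level sets are $K$-null, and let $\xi_{<f}$ consist of the points before $f$. For square integrable $\Phi,\Psi$,
\begin{equation}\label{covid}
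\Cov(\Phi,\Psi)=\int\E\big[\E(D_f\Phi\mid\xi_{<f})\,\E(D_f\Psi\mid\xi_{<f})\big]\,K(df).
\end{equation}
\end{proposition}

\end{document}
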